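\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\tE}{\tilde{\mathcal E}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\sP}{\mathsf P}

\title{A Concentration of Measure and Spin Glass Approach\\ to High-Breakdown Scatter Estimation in Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
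We study estimators of scatter defined by \emph{non-convex} criteria when the dimension $p$ is proportional to the sample size $n$. They include redescending M-estimators, S-estimators, the minimum volume ellipsoid and the minimum covariance determinant (MCD). For independent concentrated data, every criterion that is monotone in the Mahalanobis distances and regular near zero has an explicit deterministic equivalent, which describes its optimal value and its near-minimizers. For Gaussian data this equivalent does not distinguish between the subsets that the MCD may select. We prove that the selection is governed by a mixed $p$-spin glass, and that the optimal determinant is given by a \emph{Parisi formula}. This yields an all-or-nothing threshold. The MCD retains a cluster of shifted outliers in full proportion until its squared distance reaches $\exp(L_*\sqrt n)$, and discards it entirely beyond that point.
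\end{abstract}

\section{Introduction}

Given data $x_1,\dots,x_n\in\R^p$, a weight function $u\ge0$ and a parameter $\gamma\ge0$, an M-estimator of scatter is a solution of
\begin{equation}\label{eq:fp}
\hat C=\frac1n\sum_{i=1}^n u\Big(\frac1n x_i^T(\hat C+\gamma I_p)^{-1}x_i\Big)x_ix_i^T .
\end{equation}
With $M=(\hat C+\gamma I_p)^{-1}$ and $\rho'=u$, this is the stationarity equation of $-\log\det M+\gamma\tr M+\sum_i\rho(x_i^TMx_i/n)$. Two separate theories exist for estimators of this kind.

(i) If $t\mapsto tu(t)$ is non-decreasing, the criterion is geodesically convex and the regime $p\asymp n$ is well understood. Elliptical data are treated in \cite{CPS,ZCS}. Concentrated data are treated by Louart and Couillet \cite{LC}, whose paper is our starting point, and by Romanov, Kur and Nadler \cite{RKN}. However, the affine equivariant estimators in this class have a breakdown point of order at most $1/p$ \cite{Mar}.

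(ii) The estimators designed to resist a fixed fraction of outliers are the minimum covariance determinant (MCD), the minimum volume ellipsoid (MVE) \cite{Rou} and the S-estimators \cite{Dav}. Their criteria are non-convex, and their limit theory is for fixed $p$ \cite{Dav,BDJ}. Population calculations and simulations show that they deteriorate as $p$ grows \cite{Roc,RW,AY}. To our knowledge, no limit theorem for them is available when $p\asymp n$.

\medskip
This article extends the large dimensional theory from the first family to the second. It makes three contributions.

First, we remove convexity altogether. Under the concentration hypothesis of \cite{LC}, the minimization over $M$ is equivalent to an explicit deterministic problem (Theorem~\ref{th:main}). The error bound holds on a single event for all criteria at once. In particular we obtain the limiting spectra of the MCD and the MVE for elliptical data, with no moment condition on the radial part (Corollary~\ref{cor:spec}).

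Second, we solve the case in which the deterministic problem is completely degenerate, that of the MCD on Gaussian data. Since this is the model on which the MCD is calibrated, the case is a central one. The log-determinants of the subsets behave as a mixed $p$-spin glass with mixture $\xi(q)=-2\log(1-\kappa q)$, and their minimum is given by the Parisi formula (Theorem~\ref{th:parisi}).

Third, we determine how robust the MCD is against mean-shift contamination, a notoriously difficult case \cite{RW}. Detection is all-or-nothing, and it occurs only at distances that are exponential in $\sqrt n$ (Theorem~\ref{th:mask}).

\medskip
Several ingredients come from earlier work. For \emph{fixed} weights, deterministic equivalents of the resolvent and the log-determinant are classical \cite{HLN,WCDS,LC}. Our derivation borrows from Guerra's interpolation \cite{Gue} and its adaptive version \cite{BM}. The envelope in \eqref{eq:sharp} plays the role that the Moreau envelope has in convex regression \cite{EK,YLTL}. Joint Gaussian limits for finitely many overlapping Wishart matrices are proved in \cite{DP}, whereas we need the minimum over exponentially many. A Parisi constant appears as a second-order term for graph cuts in \cite{DMS}. Lemma~\ref{lem:swap} uses the polynomial approximation device of \cite{MS}, and Lemma~\ref{lem:gap} uses a perturbation argument familiar from the study of Gaussian near-maximizers \cite{DEZ}.

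\section{Main Results}

Write $X=(x_1,\dots,x_n)$, $C_i=\E[x_ix_i^T]$ and $\phi(t)=t-1-\log t$. Products of vectors of $\R^n$ are taken entrywise, $w\cdot d$ is the scalar product, and $d_{(h)}$ is the $h$-th smallest entry of $d$. The letters $M,Q$ denote positive definite $p\times p$ matrices. We set
\[
d(M)=\Big(\tfrac1n x_i^TMx_i\Big)_{i\le n},\qquad
\Lambda(Q)=\Big(\tfrac1n\tr C_iQ\Big)_{i\le n},\qquad
J(M)=-\log\det M+\gamma\tr M .
\]
Stein's loss is $\St(M,Q)=\sum_j\phi(\lambda_j(Q^{-1}M))$, where the $\lambda_j$ are the eigenvalues. The constant $K\ge1$ is fixed. The letter $K'$ denotes constants that may change from line to line and do not depend on $n$.

\subsection{A deterministic equivalent for non-convex criteria}

We consider the minimizers of
\[
\cE(M)=J(M)+F(d(M)),\qquad \cE_*=\inf\cE .
\]

\begin{assumption}\label{as:X}
The $x_i$ are independent, $\|\E x_i\|\le K$ and $n/K\le p\le Kn$. For every $f$ that is $1$-Lipschitz for the Frobenius norm, $\PP(|f(X)-\E f(X)|\ge s)\le Ke^{-s^2/K}$ for all $s>0$.
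\end{assumption}

\begin{assumption}\label{as:F}
The function $F:[0,\infty)^n\to[0,\infty]$ is non-decreasing in each coordinate and $F(0)=0$. Raising one coordinate from $d_i$ to a value $d_i'\le1/K$ increases $F$ by at most $K(d_i'-d_i)$.
\end{assumption}

The next hypothesis is needed only when $\gamma=0$.

\begin{assumption}\label{as:0}
For all unit vectors $v$ and all $s>0$, $\PP(|v^Tx_i|\le s)\le Ks$. For some integer $h_0$ with $(1+1/K)p\le h_0\le n$, $F(d)\ge h_0\log d_{(h_0)}-Kn$.
\end{assumption}

Assumption~\ref{as:F} involves no convexity, and no regularity away from zero. It covers:
\begin{itemize}
\item the M-estimators, $F=\sum_i\rho(d_i)$, for any $u=\rho'\ge0$ that is bounded near $0$;
\item the MCD, $F=\frac nh\sum_{j\le h}d_{(j)}$, and its regularized version;
\item the MVE, with $F=0$ if $d_{(h)}\le1$ and $F=\infty$ otherwise;
\item the S-estimators, with $F=0$ if $\frac1n\sum_i\rho(d_i)\le b$ and $F=\infty$ otherwise, when $\rho$ is non-decreasing and vanishes near $0$ (see Remark~\ref{rem:S} for other $\rho$).
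\end{itemize}
The last three satisfy the second part of Assumption~\ref{as:0} if $(h-p)/n$, respectively $1-p/n-b/\sup\rho$, stays above a positive constant.

The deterministic problem has one additional variable $t_i\in(0,1]$ per observation:
\begin{equation}\label{eq:det}
\tE(Q,t)=J(Q)+\sum_{i=1}^n\phi(t_i)+F\big(t\Lambda(Q)\big),\qquad \tE_*=\inf\tE .
\end{equation}
Thus the distance of $x_i$ can be brought down from its out-of-sample value $\Lambda(Q)_i$ to $t_i\Lambda(Q)_i$, at the price $\phi(t_i)$.

For $\gamma>0$ and weights $w\in[0,\infty)^n$, let $Q_w=(\gamma I_p+\frac1n\sum_iw_ix_ix_i^T)^{-1}$. Let $(\tilde Q_w,t_w)$ be the unique solution of
\begin{equation}\label{eq:sys}
Q=\Big(\gamma I_p+\frac1n\sum_it_iw_iC_i\Big)^{-1},\qquad t_i=\frac1{1+w_i\Lambda(Q)_i}.
\end{equation}

\begin{theorem}\label{th:main}
Fix $\gamma>0$ and let Assumption~\ref{as:X} hold. With $\Delta=K'\sqrt{n\log n}$, the following statements hold with probability at least $1-K'e^{-n}$, simultaneously for all $F$ satisfying Assumption~\ref{as:F}.
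\begin{enumerate}
\item[(i)] $|\cE_*-\tE_*|\le\Delta$.
\item[(ii)] For every $M$ there is $w\in[0,K]^n$ such that
\[
\big[\tE(\tilde Q_w,t_w)-\tE_*\big]+\St(M,Q_w)\le\cE(M)-\cE_*+2\Delta .
\]
\item[(iii)] For every $w\in[0,K]^n$,
\[
|\tr Q_w-\tr\tilde Q_w|+\|d(Q_w)-t_w\Lambda(\tilde Q_w)\|_1\le K'n(\log n/n)^{1/8}.
\]
\end{enumerate}
Suppose that $\gamma=0$ and that Assumption~\ref{as:0} also holds. Then, with probability tending to one, (i) and (ii) hold for a deterministic $\Delta=o(n)$ and all $M$ with $\cE(M)\le\cE_*+n$. In this case $Q_w,\tilde Q_w,t_w$ are computed with a regularization $\gamma_n\to0$.
\end{theorem}

By (ii), every near-minimizer is close to a reweighted sample precision matrix whose weights nearly solve \eqref{eq:det}. By (iii), the spectrum and the distances of that matrix are those predicted by \eqref{eq:sys}, even though its weights depend on the data. Part (iii) also applies to \emph{every} solution of \eqref{eq:fp}, for any bounded $u$.

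For an M-estimator the formula becomes
\begin{equation}\label{eq:sharp}
\tE_*=\inf_Q\Big\{J(Q)+\sum_i\rho^\sharp(\Lambda(Q)_i)\Big\},\qquad
\rho^\sharp(s)=\inf_{0<t\le1}\{\phi(t)+\rho(ts)\}.
\end{equation}
At a stationary $t$, the number $\eta=ts$ solves $\eta=s/(1+su(\eta))$. This is the equation that defines the map $\eta$ of \cite{LC}. Without their monotonicity conditions it may have several solutions, and \eqref{eq:sharp} selects the right one.

For $\omega:(0,1)\to[0,\infty)$, let $\mathrm{MP}(c,\omega)$ be the generalized Marchenko--Pastur law $\mu$. Its transform $m=\int(x+z)^{-1}d\mu(x)$ solves $zm+\int_0^1\frac{m\omega(s)}{1+cm\omega(s)}ds=1$ for $z>0$.

\begin{corollary}\label{cor:spec}
Let $x_i=\sqrt{\tau_i}z_i$, where the $z_i$ satisfy Assumption~\ref{as:X}, the first part of Assumption~\ref{as:0}, and $\E z_iz_i^T=I_p$. Suppose that the empirical law of the deterministic numbers $\tau_i>0$ converges to a probability measure on $(0,\infty)$ with quantile function $\tau(\cdot)$. Let $\gamma=0$, $p/n\to c$ and $h/n\to a$, with $0<c<a<1$. For any minimizer $\hat M$, the spectral distribution of $\hat M^{-1}$ converges weakly in probability to $\mathrm{MP}(c,\omega)$, where
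\[
\omega(s)=\frac{\tau(s)}a\mathbf 1_{s\le a}\quad\text{for the MCD},\qquad
\omega(s)=(\tau(s)-\theta)_+\mathbf 1_{s\le a}\quad\text{for the MVE},
\]
and $\theta>0$ solves $\int_0^a(1-\theta/\tau(s))_+\,ds=c$.
\end{corollary}

A general population scatter matrix is handled by affine equivariance.

\subsection{The MCD as a spin glass}

When all the $\tau_i$ are equal, \eqref{eq:det} gives the same value to every subset, and the MCD is determined at the next order. We treat its usual version, with unknown center. For $H\subset[n]$ of size $h$, let $\bar x_H$ be the mean of $(x_i)_{i\in H}$, and set
\[
S_H=\sum_{i\in H}(x_i-\bar x_H)(x_i-\bar x_H)^T,\qquad \hat H=\arg\min_{|H|=h}\det S_H .
\]
For $0<c<a<1$, put
\[
\kappa=\frac{c}{c+4a(a-c)}\in(0,1),\qquad \xi(q)=-2\log(1-\kappa q).
\]
For a non-decreasing step function $\zeta:[0,1)\to[0,\infty)$, let $\Psi_\zeta$ solve
\[
\partial_q\Psi=-\tfrac12\xi''(q)\big(\partial_x^2\Psi+\zeta(q)(\partial_x\Psi)^2\big),\qquad \Psi(1,x)=|x|.
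\]
With $g\sim\mathcal N(0,1)$, define
\begin{align}
e(\lambda)&=\inf_\zeta\Big\{\E\,\Psi_\zeta\big(0,\lambda+\sqrt{\xi'(0)}\,g\big)-\frac12\int_0^1q\,\xi''(q)\zeta(q)\,dq\Big\},\label{eq:e}\\
\sP(a,c)&=\inf_{\lambda\in\R}\{e(\lambda)-(2a-1)\lambda\}.\nonumber
\end{align}

\begin{theorem}\label{th:parisi}
Let the $x_i$ be independent $\mathcal N(\mu,\Sigma)$ with $\Sigma$ invertible. Let $p/n\to c$ and $h/n\to a$, with $0<c<a<1$. Then, in probability,
\[
\log\det S_{\hat H}=\log\det\Sigma+\sum_{j=1}^p\log(h-j)-\sqrt n\,\sP(a,c)+o(\sqrt n).
\]
\end{theorem}

As $c\to0$, only the linear term of $\xi$ matters. One then recovers the value obtained by keeping the $h$ points closest to $\mu$ in the metric $\Sigma^{-1}$. For $c>0$, interactions of all orders between the observations are present.

\begin{theorem}\label{th:mask}
In the setting of Theorem~\ref{th:parisi}, add a vector $m=m_n$ to the observations indexed by a deterministic set $\cB$, where $|\cB|/n\to\varepsilon$ and $0<\varepsilon<\min(a,1-a)$. Put
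\[
L_n=\frac{\log(1+m^T\Sigma^{-1}m)}{\sqrt n},\qquad
L_*=\sP(a,c)-\sqrt{1-\varepsilon}\;\sP\Big(\frac a{1-\varepsilon},\frac c{1-\varepsilon}\Big).
\]
Then $L_*>0$, and:
\begin{enumerate}
\item[(i)] if $\limsup L_n<L_*$, then $|\hat H\cap\cB|/h\to\varepsilon$ in probability;
\item[(ii)] if $\liminf L_n>L_*$, then $\PP(\hat H\cap\cB=\emptyset)\to1$.
\end{enumerate}
\end{theorem}

Below the threshold, the MCD subset is as contaminated as a subset drawn at random. Its mean then has the same leading bias $\varepsilon m$ as the sample mean. A positive breakdown point is therefore compatible with errors of size $\exp(L\sqrt n/2)$, for any $L<L_*$.

\section{Preliminaries for the study of the reweighted resolvent}

Throughout this section $\gamma>0$.

\subsection{The deterministic equivalent as a minimizer}

We shall use two elementary identities. For $S$ positive definite and $y\ge0$,
\begin{gather}
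\tr(SM)-\log\det M=p+\log\det S+\St(M,S^{-1}),\label{eq:id1}\\
\log(1+y)=\min_{t>0}\{\phi(t)+ty\},\quad\text{attained at }t=1/(1+y).\label{eq:id2}
\end{gather}
Let $\Phi(w)$ and $\tilde\Phi(w)$ be the values of the two problems for the linear criterion $F(d)=w\cdot d$. By \eqref{eq:id1},
\[
\Phi(w)=p-\log\det Q_w,\qquad \tilde\Phi(w)=p+\min_t\psi_w(t),
\]
where
\[
\psi_w(t)=\log\det\Big(\gamma I_p+\frac1n\sum_it_iw_iC_i\Big)+\sum_i\phi(t_i).
\]

\begin{lemma}\label{lem:basic}
The system \eqref{eq:sys} has a unique solution, which is the unique minimizer in the definition of $\tilde\Phi(w)$. The functions $\Phi$ and $\tilde\Phi$ are concave and $C^1$ in $(w,\gamma)$, with
\[
\nabla_w\Phi=d(Q_w),\quad \partial_\gamma\Phi=\tr Q_w,\qquad
\nabla_w\tilde\Phi=t_w\Lambda(\tilde Q_w),\quad \partial_\gamma\tilde\Phi=\tr\tilde Q_w .
\]
Moreover $w_i\partial_{w_i}\Phi\le1$ and $w_i\partial_{w_i}\tilde\Phi\le1$.
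\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, the determinant in $\psi_w$ is a polynomial in $t$ with nonnegative coefficients. Its logarithm is therefore convex in $s=\log t$. Since $\phi(e^s)=e^s-1-s$, the function $\psi_w$ is coercive in $s$, with Hessian at least $\mathrm{Diag}(t)$. Its critical point equation is \eqref{eq:sys}, whose solution lies in $(0,1]^n$.

Both $\Phi$ and $\tilde\Phi$ are minima of affine functions of $(w,\gamma)$, with minimizers that are unique and continuous. This gives the concavity and the derivatives. Finally, $w_ix_ix_i^T/n\preceq Q_w^{-1}$ gives $w_id(Q_w)_i\le1$, and \eqref{eq:sys} gives $w_it_i\Lambda(\tilde Q_w)_i=1-t_i$.
\end{proof}

\subsection{An estimate that is uniform in the weights}

Assumption~\ref{as:X} has three standard consequences:
\begin{equation}\label{eq:std}
\|C_i\|\le K',\qquad \PP(\|X\|>K'\sqrt n)\le K'e^{-n},\qquad \Var(x_i^TAx_i)\le K'n\|A\|^2\quad(A\succeq0).
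\end{equation}
The first follows from the concentration of linear forms, and the second from the same fact with a net argument \cite{Ver}. For the third, apply the assumption to $\|A^{1/2}x_i\|$, which is $\|A\|^{1/2}$-Lipschitz and has mean at most $K'\sqrt{n\|A\|}$.

The key point is that $\Phi(w)$, which is of order $n$, has sub-Gaussian fluctuations of order one. This leaves room for a union bound over all the weights.

\begin{proposition}\label{pr:unif}
Fix $0<\gamma_0<B$. With probability at least $1-K'e^{-n}$, we have $\|X\|\le K'\sqrt n$ and
\[
|\Phi(w)-\tilde\Phi(w)|\le K'\sqrt{n\log n}\qquad\text{for all }w\in[0,B]^n,\ \gamma\in[\gamma_0,B].
\]
\end{proposition}

\begin{proof}
Let us first show that $|\E\Phi(w)-\tilde\Phi(w)|\le K'$. For $t\in(0,1]^n$, set
\[
A_i=\gamma I_p+\frac1n\sum_{j\le i}t_jw_jC_j+\frac1n\sum_{j>i}w_jx_jx_j^T,\qquad
R_i=\Big(A_i-\frac{t_iw_i}nC_i\Big)^{-1},
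\]
and $a_i=\frac1n\E\tr C_iR_i$. The matrix $R_i$ is independent of $x_i$ and has norm at most $1/\gamma$. Furthermore,
\[
\log\det A_{i-1}-\log\det A_i=\log\Big(1+\frac{w_i}nx_i^TR_ix_i\Big)-\log\det\Big(I_p+\frac{t_iw_i}nR_iC_i\Big).
\]
Resampling one column changes $R_i$ by a matrix of rank at most two. The Efron--Stein inequality thus gives $\Var(\frac1n\tr C_iR_i)\le K'/n$. Together with \eqref{eq:std}, this yields $\Var(\frac1nx_i^TR_ix_i)\le K'/n$. Expanding both logarithms to second order and summing over $i$,
\[
\E\log\det A_0=\log\det A_n+\sum_i\big[\log(1+w_ia_i)-t_iw_ia_i\big]+O(1),
\]
uniformly in $t$.

By \eqref{eq:id2}, the bracket is at most $\phi(t_i)$. Hence $\E\log\det A_0\le\psi_w(t)+K'$ for every $t$. Now $a_i$ depends only on $t_1,\dots,t_{i-1}$, so we may choose $t_i=1/(1+w_ia_i)$ recursively. For this choice the bracket equals $\phi(t_i)$, and $\E\log\det A_0\ge\psi_w(t)-K'$. Since $A_0=Q_w^{-1}$, the claim follows.

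The gradient of $\Phi(w)$ with respect to $X$ is $\frac2nQ_wX\mathrm{Diag}(w)$. Its squared Frobenius norm is at most $\frac{4B}n\tr Q_w\le K'$. Consequently
\[
\PP(|\Phi(w)-\E\Phi(w)|\ge s)\le Ke^{-s^2/K'}.
\]
A grid of mesh $1/n$ in $(w,\gamma)$ has at most $e^{K'n\log(2n)}$ points, and a union bound proves the estimate on this grid. When $\|X\|\le K'\sqrt n$, Lemma~\ref{lem:basic} shows that both functions vary by at most $K'$ on each cell of the grid.
\end{proof}

\section{Estimation of the non-convex scatter matrices}

\subsection{Strategy of the proof}

Once the distances $d$ are prescribed, the remaining problem in $M$ is convex, and its dual involves the data only through $\Phi$. All the non-convexity lies in the choice of $d$, and Proposition~\ref{pr:unif} is insensitive to that choice. The next lemma shows that bounded dual variables suffice.

Let $f$ be either $\Phi$ or $\tilde\Phi$, and put
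\[
V_f(w)=f(w)-w\cdot\nabla f(w)+F(\nabla f(w)).
\]
By Lemma~\ref{lem:basic}, $V_\Phi(w)=\cE(Q_w)$ and $V_{\tilde\Phi}(w)=\tE(\tilde Q_w,t_w)$.

\begin{lemma}\label{lem:dual}
Let $d\in[0,\infty)^n$, and let $w$ maximize $f(w)-w\cdot d$ over $[0,K]^n$. Then
\[
V_f(w)\le f(w)-w\cdot d+F(d).
\]
\end{lemma}

\begin{proof}
Set $d'=\nabla f(w)$. By optimality, $d_i'<d_i$ forces $w_i=0$, and $d_i'>d_i$ forces $w_i=K$. In the second case $d_i'\le1/K$, by Lemma~\ref{lem:basic}. Assumption~\ref{as:F} then gives
\[
F(d')\le F(\max(d,d'))\le F(d)+K\sum_i(d_i'-d_i)_+=F(d)+w\cdot(d'-d).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} for $\gamma>0$]
We work on the event of Proposition~\ref{pr:unif}, with $\gamma_0=\gamma/2$ and $B=K+2+2\gamma$. Given $M$, apply Lemma~\ref{lem:dual} with $f=\tilde\Phi$ and $d=d(M)$. By \eqref{eq:id1},
\begin{equation}\label{eq:a}
\tE(\tilde Q_w,t_w)\le\Phi(w)-w\cdot d+F(d)+\Delta=\cE(M)-\St(M,Q_w)+\Delta .
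\end{equation}
Given $(Q,t)$, apply the lemma with $f=\Phi$ and $d=t\Lambda(Q)$. This produces another $w$, for which
\begin{equation}\label{eq:b}
\cE(Q_w)\le\tilde\Phi(w)-w\cdot d+F(d)+\Delta\le\tE(Q,t)+\Delta .
\end{equation}
These two inequalities prove (i) and (ii).

For (iii), we may take $n$ large. Let $\eta=(\log n/n)^{1/4}$ and $w'=w+\eta\mathbf 1$. The Hessian of $\Phi$ in $w$ is minus the entrywise square of $\frac1nX^TQ_wX$, so its norm is at most $K'$. Since $\tilde\Phi$ is concave, every $v\in\{-\eta,\eta\}^n$ satisfies
\[
\big(\nabla\Phi(w')-\nabla\tilde\Phi(w')\big)\cdot v\le2\Delta+K'n\eta^2 .
\]
Hence $\|\nabla\Phi(w')-\nabla\tilde\Phi(w')\|_1\le K'n\eta$. The same argument in the variable $\gamma$, at the point $w$, gives $|\tr Q_w-\tr\tilde Q_w|\le K'n\eta$.

It remains to move the gradients from $w'$ back to $w$. Clearly $\|Q_w-Q_{w'}\|\le K'\eta$. On the deterministic side,
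\[
\psi_w(t_{w'})\le\psi_{w'}(t_{w'})\le\psi_{w'}(t_w)\le\psi_w(t_w)+K'n\eta .
\]
Both $t_w$ and $t_{w'}$ lie in $[1/K',1]^n$, where $\psi_w$ is strongly convex in $\log t$. Therefore $\|t_w-t_{w'}\|_2^2\le K'n\eta$. By \eqref{eq:sys}, $\|\tilde Q_w-\tilde Q_{w'}\|\le K'\sqrt\eta$. Each of the two gradients thus moves by at most $K'n\sqrt\eta$ in $\ell^1$.
\end{proof}

\subsection{Removing the regularization}

\begin{proof}[Proof of Theorem~\ref{th:main} for $\gamma=0$]
We show that near-minimizers of both problems have trace at most $K'n$. Testing a small constant multiple of $I_p$, with $t=\mathbf 1$, gives $\cE_*,\tE_*\le K'n$.

Write $s=\tr M/p$, so that $-\log\det M\ge-p\log s$. Apply Lemma~\ref{lem:smin} to the $h_0$ points with the smallest distances. It gives $d(M)_{(h_0)}\ge s/K'$, and Assumption~\ref{as:0} yields
\[
\cE(M)\ge(h_0-p)\log s-K'n .
\]
Next write $s=\tr Q/p$ and $d=t\Lambda(Q)$. The small-ball bound implies $C_i\succeq I_p/K'$, so $\Lambda(Q)_i\ge s/K'$. Each of the $h_0$ indices with the smallest $d_i$ then satisfies
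\[
\phi(t_i)\ge-1-\log t_i\ge\log s-\log d_{(h_0)}-K'.
\]
Adding the lower bound on $F(d)$ gives $\tE(Q,t)\ge(h_0-p)\log s-K'n$.

Both criteria are also at least $-p\log s$. So both infima are finite, and $s\le K'$ at every point within $n$ of the infimum. A regularization $\gamma'>0$ raises both criteria everywhere, and raises them by at most $K'\gamma'n$ at such points. Hence \eqref{eq:a} and \eqref{eq:b}, applied with $\gamma'$, hold for the unregularized criteria at these points, with $\Delta$ replaced by $K'\gamma'n+K'(\gamma')\sqrt{n\log n}$. Let $\gamma'=\gamma_n$ tend to zero slowly enough.
\end{proof}

\begin{remark}\label{rem:S}
Let $\rho$ be non-decreasing and $K$-Lipschitz with $\rho(0)=0$, for instance the biweight. The function $\rho((\cdot-\eta)_+)$ vanishes near zero and lies between $\rho-K\eta$ and $\rho$. So, for every fixed small $\eta>0$, the optimal value of the S-estimator at level $b$ lies between the deterministic values at the levels $b\pm K\eta$, up to $o(n)$.
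\end{remark}

\begin{remark}
The model $x_i=\sqrt{\tau_i}z_i+m$ of \cite{LC} satisfies Assumption~\ref{as:X} when the $\tau_i$ are bounded. For a bounded $\rho$, deleting the observations with $\tau_i>T$ changes the criterion of the M-estimator by at most $\sup\rho$ per observation. Since (ii) concerns near-minimizers, it applies to any tight family $(\tau_i)$ after this deletion.
\end{remark}

\subsection{Spectra of the MCD and the MVE}

\begin{proof}[Proof of Corollary~\ref{cor:spec}]
Both criteria have the form $F(d)=\min_{|H|=h}\sum_{i\in H}\rho(d_i)$ with $\rho$ convex. Let $t_*(s)$ be the minimizer in \eqref{eq:sharp}.
\begin{itemize}
\item For the MCD, $\rho(d)=nd/h$, $t_*(s)=1/(1+ns/h)$ and $\rho^\sharp=-\log t_*$.
\item For the MVE, $\rho=\infty\cdot\mathbf 1_{(1,\infty)}$, $t_*(s)=\min(1,1/s)$ and $\rho^\sharp=\phi(t_*)$.
\end{itemize}
In both cases $\rho^\sharp$ is non-decreasing and convex in $\log s$, with derivative $1-t_*$ in that variable. Also, $t_*$ is a continuous function of $\rho^\sharp$. In limits we replace $h/n$ by $a$.

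Let $\mathcal I=\{i:\tau_i\notin[1/T_n,T_n]\}$. We let $T_n\to\infty$ slowly enough for Theorem~\ref{th:main} to apply with errors $o(n)$, after the $\tau_i$ with $i\in\mathcal I$ are reset to $1$. By tightness, $|\mathcal I|=o(n)$. The criterion $F$ lies between the two criteria that use only subsets of $\mathcal I^c$, of sizes $h'=h-|\mathcal I|$ and $h$ respectively.

Here $C_i=\tau_iI_p$. By the arithmetic-geometric mean inequality, we may restrict \eqref{eq:det} to $Q=\frac np\ell I_p$, for which $\Lambda(Q)_i=\ell\tau_i$. Minimize over $t$ and $H$, and divide by $n$. Up to the same additive constant, both bounding problems converge to the minimization of
\[
\ell\mapsto-c\log\ell+\int_0^a\rho^\sharp(\ell\tau(s))\,ds .
\]
This function is convex in $\log\ell$. Its unique minimizer $\ell_*$ solves $\int_0^a(1-t_*(\ell_*\tau(s)))\,ds=c$. By (i), the two bounding problems have the same value up to $o(n)$. So $\hat M$ is an $o(n)$-minimizer of the problem with subsets of size $h'$.

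Let $w$ be given by (ii), and write $\tilde Q_w=\frac np\ell I_p$ and $t=t_w$. Let $H\subset\mathcal I^c$ be an optimal subset for $(\tilde Q_w,t)$. Convexity forces $\ell\to\ell_*$. The following three nonnegative parts of the excess cost are $o(n)$:
\[
\sum_{i\notin H}\phi(t_i),\qquad
\sum_{i\in H}\big[\phi(t_i)+\rho(\ell\tau_it_i)-\rho^\sharp(\ell\tau_i)\big],\qquad
\sum_{i\in H}\rho^\sharp(\ell\tau_i)-\sum_{j\le h'}\rho^\sharp(\ell\tau_{(j)}).
\]
Here the order statistics are taken in $\mathcal I^c$.

Since $\phi''\ge1$ on $(0,1]$, the first two bounds show that, in mean square, $t_i$ is close to $1$ outside $H$ and to $t_*(\ell\tau_i)$ on $H$. After sorting, the third expression is a sum of nonnegative terms, so it identifies the empirical law of $\rho^\sharp(\ell\tau_i)$ on $H$. By \eqref{eq:sys}, $\tau_iw_i=(1/t_i-1)/\ell$. The empirical law of $(\tau_iw_i)$ therefore converges to the law of $\omega(s)$ for $s$ uniform, with $\theta=1/\ell_*$.

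Apply (iii) with any fixed $z>0$ in place of $\gamma$. It shows that the spectral distribution of $\frac1n\sum_i\tau_iw_iz_iz_i^T$, and hence that of $Q_w^{-1}$, tends to $\mathrm{MP}(c,\omega)$. Finally, $\St(\hat M,Q_w)=o(n)$ means that all but $o(n)$ eigenvalues of $Q_w^{-1}\hat M$ are $1+o(1)$. The Courant--Fischer formula transfers the limit to $\hat M^{-1}$.
\end{proof}

\section{The glassy structure of the MCD}

\subsection{Setting and strategy of the proof}

By affine equivariance we take $\mu=0$ and $\Sigma=I_p$. Let $y_1,\dots,y_p\in\R^n$ be the \emph{rows} of $X$. Let $P_j^H$ be the orthogonal projector onto the vectors that are supported on $H$ and orthogonal to $\mathbf 1,y_1,\dots,y_{j-1}$. Almost surely, its rank is $r_j=h-j\ge n/K'$. Gram--Schmidt orthogonalization gives $\det S_H=\prod_j\|P_j^Hy_j\|^2$. Hence
\[
U(H):=\sqrt n\Big(\log\det S_H-\sum_{j=1}^p\log r_j\Big)=\sum_{j=1}^pU_j(H),\qquad
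U_j(H)=\sqrt n\log\frac{\|P_j^Hy_j\|^2}{r_j}.
\]
Given the previous rows, $U_j$ is nearly a Gaussian process, with covariance $2n\tr(P_j^HP_j^{H'})/r_j^2$. We show that this covariance depends only on $|H\cap H'|$, uniformly over all pairs. We then replace the $U_j$ by Gaussian processes, one at a time.

\subsection{Overlaps of the projectors}

\begin{lemma}\label{lem:overlap}
Write $s=|H\cap H'|$. In probability,
\[
\frac1n\max_{j\le p}\max_{H,H'}\Big|\tr(P_j^HP_j^{H'})-\frac{s\,r_j^2}{h^2-js}\Big|\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Fix $H$ and $H'$. Write $P=P_j^H$, $P'=P_j^{H'}$ and $T_j=\tr PP'\in[0,r_j]$. We have $P_{j+1}^H=P-vv^T$ with $v=Py_j/\|Py_j\|$, and likewise for $H'$ with $v'$. Hence
\[
T_{j+1}=T_j-v^TP'v-v'^TPv'+(v^Tv')^2 .
\]
Given the past, the quadratic forms of $y_j$ with matrices $P$ and $P'$ have mean $r_j$. Those with matrices $PP'P$, $P'PP'$ and $PP'$ have mean $T_j$. All these matrices have norm at most one. Write
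\[
T_{j+1}-T_j=-\frac{2T_j}{r_j}+\frac{T_j^2}{r_j^2}+e_j .
\]
Then $|e_j|\le K'$ always. For fixed $\eta\in(0,1)$, the Hanson--Wright inequality \cite{Ver} shows that $|e_j|>\eta$ has conditional probability at most $K'e^{-\eta^2n/K'}$.

The probability that this happens for more than $\eta n$ indices $j$ is therefore at most $2^n(K'e^{-\eta^2n/K'})^{\eta n}$. This bound survives a union over the $4^n$ pairs $(H,H')$. So, with probability tending to one, $\sum_j|e_j|\le K'\eta n$ for all pairs.

The function $T_j^*=s(h-j)^2/(h^2-js)$ takes values in $[0,r_j]$ and solves $dT/dj=-2T/r_j+T^2/r_j^2$. It thus satisfies the same recursion with errors $O(1/n)$. The drift is $K'/n$-Lipschitz on $[0,r_j]$, and both $T_1$ and $T_1^*$ equal $s+O(1)$. Gronwall's lemma gives $|T_j-T_j^*|\le K'(\eta n+1)$.
\end{proof}

\subsection{Comparison with a Gaussian field}

Let $G_1,\dots,G_p$ be independent centered Gaussian processes on the subsets of size $h$, independent of the data, with
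\begin{equation}\label{eq:G}
\E\,G_j(H)G_j(H')=\frac{2ns}{h^2-js},\qquad s=|H\cap H'| .
\end{equation}
This is a valid covariance, being a power series with nonnegative coefficients in the scalar product $s=\mathbf 1_H\cdot\mathbf 1_{H'}$. Put $G=\sum_jG_j$.

\begin{proposition}\label{pr:comp}
Uniformly over nonempty deterministic families $\cH$ of subsets of size $h$,
\[
\E\Big|\min_{\cH}U-\E\min_{\cH}G\Big|=o(n).
\]
\end{proposition}

\begin{proof}
Fix $\beta>0$ and define
\[
\Xi_j=\log\sum_{H\in\cH}\exp\Big(-\beta\sum_{l\le j}U_l(H)-\beta\sum_{l>j}G_l(H)\Big).
\]
Then
\[
\Xi_j-\Xi_{j-1}=\log\int e^{-\beta U_j}d\pi_j-\log\int e^{-\beta G_j}d\pi_j,
\]
where the probability measure $\pi_j$ on $\cH$ depends only on $y_1,\dots,y_{j-1}$ and $(G_l)_{l>j}$. We condition on these variables and check the hypotheses of Lemma~\ref{lem:swap}.

Conditionally, $U_j(H)$ has the law of $\sqrt n\log(\chi^2_r/r)$ with $r=r_j$. For fixed real $\lambda$ and large $n$,
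\[
\E e^{\lambda U_j(H)}=(2/r)^{\lambda\sqrt n}\,\frac{\Gamma(r/2+\lambda\sqrt n)}{\Gamma(r/2)}\le K'(\lambda).
\]
The variables $G_j(H)$ have bounded variance, so they satisfy the same bound.

Next, fix $k$ and $\lambda\in\R^k$. For any $H_1,\dots,H_k$,
\[
\sum_l\lambda_lU_j(H_l)=y_j^TAy_j-\tr A+O_\PP(n^{-1/2}),\qquad A=\frac{\sqrt n}{r_j}\sum_l\lambda_lP_j^{H_l}.
\]
Since $\|A\|\le K'/\sqrt n$ and $\|A\|_F\le K'$, diagonalizing $A$ gives
\[
\E\exp\big(i(y_j^TAy_j-\tr A)\big)=\exp(-\|A\|_F^2)+O(n^{-1/2}).
\]
By Lemma~\ref{lem:overlap}, outside an event of probability $o(1)$ determined by the previous rows,
\[
2\|A\|_F^2=\Var\Big(\sum_l\lambda_lG_j(H_l)\Big)+o(1),
\]
uniformly in $H_1,\dots,H_k$.

Lemma~\ref{lem:swap} holds along arbitrary sequences. It therefore shows that the conditional expectation of $\Xi_j-\Xi_{j-1}$ is $o(1)$ off the exceptional event, uniformly in $j$, $\cH$ and the conditioning. On that event the conditional expectation is bounded. Summing over $j$ gives $\E\Xi_p-\E\Xi_0=o(n)$.

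The variable $\Xi_p$ is a symmetric function of the rows. It differs from a function of $y_1,\dots,y_{p-1}$ by $\log\int e^{-\beta U_p}d\pi_p$, which has a bounded second moment. The Efron--Stein inequality gives $\Var\Xi_p\le K'(\beta)n$.

Finally, $-\Xi_p/\beta$ and $-\Xi_0/\beta$ are within $n\log2/\beta$ of $\min_\cH U$ and $\min_\cH G$ respectively. Let $n\to\infty$ and then $\beta\to\infty$.
\end{proof}

\subsection{Identification of the constant}

We use the Parisi formula in the following form. Let $\xi(q)=\sum_{k\ge1}\beta_k^2q^k$ have radius of convergence larger than one. Let $\mathcal G$ be the centered Gaussian process on $\{-1,1\}^n$ with covariance $n\xi(\sigma\cdot\sigma'/n)$. Then, with $e$ as in \eqref{eq:e},
\begin{equation}\label{eq:parisi}
\frac1n\E\max_\sigma\Big(\mathcal G(\sigma)+\lambda\sum_i\sigma_i\Big)\longrightarrow e(\lambda).
\end{equation}
At positive temperature this is due to Guerra, Talagrand and Panchenko \cite{Gue,Tal,Pan}. See \cite{MP} for a version with general external fields, and \cite{AC} for zero temperature.\footnote{With the infimum taken over step functions, \eqref{eq:parisi} follows directly from the positive temperature formula, because $0\le\beta^{-1}\log(2\cosh\beta x)-|x|\le\beta^{-1}\log2$. The faster decay of $\beta_k$ that is sometimes assumed is removed by truncating $\xi$, since both sides of that formula are continuous under truncation.}

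\begin{proof}[Proof of Theorem~\ref{th:parisi}]
By Proposition~\ref{pr:comp} and the symmetry of $G$, it suffices to show that $\frac1n\E\max G\to\sP(a,c)$. Summing \eqref{eq:G} over $j$,
\[
\E\,G(H)G(H')=-2n\log(1-ps/h^2)+O(1).
\]
Identify $H$ with $\sigma=2\,\mathbf 1_H-\mathbf 1$, so that $q=\sigma\cdot\sigma'/n=1-4(h-s)/n$. The choice of $\kappa$ gives, uniformly in $s$,
\[
\frac{1-ps/h^2}{1-p/h}=1+\frac{p(h-s)}{h(h-p)}=\frac{1-\kappa q}{1-\kappa}+o(1).
\]
So the increments of $G$ and $\mathcal G$ have the same variances, up to $o(n)$.

If the increment variances of two centered Gaussian vectors of length $N$ differ by at most $\delta$, their expected maxima differ by at most $\sqrt{\delta\log N}$ \cite{Cha}. We may therefore replace $G$ by $\mathcal G$, restricted to the slice $\sum_i\sigma_i=2h-n$.

For each $\lambda$, \eqref{eq:parisi} bounds the limit superior of the normalized expected maximum over the slice by $e(\lambda)-(2a-1)\lambda$. To prove the converse, we first check that $e$ is differentiable. Each $\Psi_\zeta(0,\cdot)$ is $1$-Lipschitz. So the expression in braces in \eqref{eq:e} has second derivative in $\lambda$ at most $\xi'(0)^{-1/2}$, and $e$ is semiconcave. By \eqref{eq:parisi} it is also convex, hence $C^1$. As $|\lambda|\le e(\lambda)\le|\lambda|+e(0)$, there is a $\lambda$ with $e'(\lambda)=2a-1$.

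By Gaussian concentration, the convergence in \eqref{eq:parisi} also holds in probability without the expectation. The magnetization $\frac1n\sum_i\sigma_i$ of a maximizer is a subgradient in $\lambda$ of the normalized maximum, so it tends to $2a-1$. Flipping $o(n)$ spins thus brings this maximizer to the slice.

For two configurations that differ at no more than $\delta n$ sites, the increment of $\mathcal G$ has variance at most $K'\delta n$. The expected maximum of all such increments is therefore at most $K'\sqrt\delta\,n$, and the flips cost $o(n)$. Hence the normalized maximum over the slice tends in probability to $e(\lambda)-(2a-1)\lambda=\sP(a,c)$. By Gaussian concentration, so does its mean.
\end{proof}

\subsection{The masking threshold}

We keep the notation $X$, $S_H$, $U$ for the \emph{unshifted} data, and write $S_H^m$ for the shifted data. The next lemma shows that the shift costs essentially the same amount, whatever the positive number of outliers in $H$.

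\begin{lemma}\label{lem:shift}
With probability tending to one, simultaneously for all $H$,
\[
\log\det S_H^m=\log\det S_H+\sqrt n\,L_n\mathbf 1_{H\cap\cB\ne\emptyset}+O(\log n).
\]
\end{lemma}

\begin{proof}
Rotate $m$ onto the last coordinate axis. Only the last Gram--Schmidt factor changes. It becomes $\|P_p^Hv_H\|^2$, where $v_H=P_1^H(y_p+\|m\|\mathbf 1_\cB)$. There is nothing to prove if $H\cap\cB=\emptyset$. Otherwise $k=|H\cap\cB|$ lies in $[1,h-1]$, because $\varepsilon<a$. Then $\|P_1^H\mathbf 1_\cB\|^2=k(h-k)/h\ge1/2$.

The projector $P_p^H$ is independent of $v_H$, and is uniformly distributed among the projectors of rank $h-p$ in the range of $P_1^H$. So $\|P_p^Hv_H\|^2/\|v_H\|^2$ has the law $\mathrm{Beta}(\frac{h-p}2,\frac{p-1}2)$. It falls below $n^{-2}$ with probability at most $K'^nn^{-(h-p)}$. Also, $v_H$ has a density bounded by one in dimension $h-1$, so $\PP(\|v_H\|\le1)\le(K'/\sqrt n)^{h-1}$. Both bounds survive a union over $H$.

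We may also assume $\|y_p\|\le2\sqrt n$. Then $\|v_H\|\le2\sqrt n(1+\|m\|)$, and $\|v_H\|\ge\|m\|/2$ whenever $\|m\|\ge n$. Altogether, the new factor equals $(1+\|m\|^2)n^{O(1)}$. The same estimates with $m=0$ show that the old factor is $n^{O(1)}$.
\end{proof}

For $0<\eta<\varepsilon a$, let $\cH_\eta$ be the family of subsets with $\big||H\cap\cB|-\varepsilon h\big|\ge\eta n$. For large $n$ it contains all the subsets that avoid $\cB$, and such subsets exist since $\varepsilon<1-a$.

\begin{lemma}\label{lem:gap}
There is $\delta=\delta(\eta)>0$ such that $\PP(\min_{\cH_\eta}U\ge\min U+\delta n/4)\to1$.
\end{lemma}

\begin{proof}
For a standard Gaussian vector $g\in\R^n$, write $g(H)=\sum_{i\in H}g_i$. The term of \eqref{eq:G} that is linear in $s$ shows that $G$ can be realized as $G'+b\,g$. Here $G'$ is independent of $g$, and $b^2=2np/h^2\ge1/K'$.

Let $g'$ be an independent copy of $g$, and let $\vartheta>0$. The process $G+\vartheta g'$ has the law of $G+(\sqrt{b^2+\vartheta^2}-b)g$. Hence
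\[
\E\min(G+\vartheta g')\ge\E\min G-K'\vartheta^2n .
\]
Let $\mathcal A=\{H:G(H)\le\min G+\delta n\}$. Restricting the minimum to $\mathcal A$ gives
\[
\E\min(G+\vartheta g')\le\E\min G+\delta n-\vartheta\,\E\max_{\mathcal A}g' .
\]
With $\vartheta=\sqrt\delta$, we obtain $\E\max_{\mathcal A}g'\le K'\sqrt\delta\,n$.

The law of $G$ is invariant under permutations. To compute $\E\min_{\cH_\eta}G$, we may therefore take $\cB$ uniformly distributed with its given size, and independent of $G$. Couple $\cB$ to a set with independent Bernoulli$(\varepsilon)$ indicators, so that the expected size of the symmetric difference is $o(n)$. Symmetrization, contraction, and the comparison of Rademacher with Gaussian averages \cite{Ver} give
\[
\E\max_{H\in\mathcal A}\big||H\cap\cB|-\varepsilon h\big|\le K'\,\E\max_{\mathcal A}g'+o(n)\le K'\sqrt\delta\,n+o(n).
\]
For small $\delta$, Markov's inequality shows that $\mathcal A\cap\cH_\eta=\emptyset$ with probability at least $1/2$. Thus $\E\min_{\cH_\eta}G\ge\E\min G+\delta n/2$. Now apply Proposition~\ref{pr:comp} to $\cH_\eta$ and to the family of all subsets.
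\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mask}]
By Lemma~\ref{lem:shift}, $\hat H$ minimizes
\[
\frac1nU(H)+L_n\mathbf 1_{H\cap\cB\ne\emptyset}
\]
up to an error $o(1)$. Theorem~\ref{th:parisi} gives $\frac1n\min U\to-\sP(a,c)$. Applied to the $n-|\cB|$ clean observations, it also gives
\[
\frac1n\min_{H\cap\cB=\emptyset}U(H)\longrightarrow-\sqrt{1-\varepsilon}\;\sP\Big(\frac a{1-\varepsilon},\frac c{1-\varepsilon}\Big)=-\sP(a,c)+L_* .
\]
The clean subsets belong to $\cH_\eta$, so Lemma~\ref{lem:gap} shows that $L_*>0$. The remaining statements hold with probability tending to one.

If $\liminf L_n>L_*$, every subset that meets $\cB$ is worse than the best clean subset. This proves (ii).

If $\limsup L_n<L_*$, the minimizer of $U$ is better than every clean subset, even after paying $L_n$. So $\hat H$ meets $\cB$, and consequently $U(\hat H)\le\min U+o(n)$. By Lemma~\ref{lem:gap}, $\hat H\notin\cH_\eta$ for each fixed $\eta$. This proves (i).
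\end{proof}

\section{Conclusion}

Concentration of measure makes the deterministic equivalent of a reweighted covariance matrix valid for all weights at once. Contraction and convexity are then unnecessary, and the high-breakdown estimators obey the same variational formula as the monotone ones. For the MCD on Gaussian data, the ties left by this formula are broken by a spin glass. Its energy, of order $\sqrt n$, outweighs the logarithmic cost of including outliers until they are exponentially far away.

Two limitations remain. Theorem~\ref{th:main} takes the center as known, as in \cite{LC}. Theorems~\ref{th:parisi} and~\ref{th:mask} allow an unknown center, but are proved for Gaussian data only. We expect them to extend to isotropic concentrated vectors with a small-ball property, with the Gaussian external field replaced by the fluctuations of $\|x_i\|^2$. We have not proved this.

\begin{thebibliography}{99}\small
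\bibitem{AY} J. Adrover and V. Yohai. Projection estimates of multivariate location. \emph{Ann. Statist.} 30, 2002.
\bibitem{AC} A. Auffinger and W.-K. Chen. Parisi formula for the ground state energy in the mixed $p$-spin model. \emph{Ann. Probab.} 45, 2017.
\bibitem{BM} J. Barbier and N. Macris. The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. \emph{Probab. Theory Related Fields} 174, 2019.
\bibitem{BDJ} R. Butler, P. L. Davies and M. Jhun. Asymptotics for the minimum covariance determinant estimator. \emph{Ann. Statist.} 21, 1993.
\bibitem{Cha} S. Chatterjee. An error bound in the Sudakov--Fernique inequality. arXiv:math/0510424.
\bibitem{CPS} R. Couillet, F. Pascal and J. W. Silverstein. The random matrix regime of Maronna's M-estimator with elliptically distributed samples. \emph{J. Multivariate Anal.} 139, 2015.
\bibitem{Dav} P. L. Davies. Asymptotic behaviour of S-estimates of multivariate location parameters and dispersion matrices. \emph{Ann. Statist.} 15, 1987.
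\bibitem{DMS} A. Dembo, A. Montanari and S. Sen. Extremal cuts of sparse random graphs. \emph{Ann. Probab.} 45, 2017.
\bibitem{DEZ} J. Ding, R. Eldan and A. Zhai. On multiple peaks and moderate deviations for the supremum of a Gaussian field. \emph{Ann. Probab.} 43, 2015.
\bibitem{DP} I. Dumitriu and E. Paquette. Spectra of overlapping Wishart matrices and the Gaussian free field. \emph{Random Matrices Theory Appl.} 7, 2018.
\bibitem{EK} N. El Karoui, D. Bean, P. Bickel, C. Lim and B. Yu. On robust regression with high-dimensional predictors. \emph{Proc. Natl. Acad. Sci. USA} 110, 2013.
\bibitem{Gue} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233, 2003.
\bibitem{HLN} W. Hachem, P. Loubaton and J. Najim. Deterministic equivalents for certain functionals of large random matrices. \emph{Ann. Appl. Probab.} 17, 2007.
\bibitem{LC} C. Louart and R. Couillet. A concentration of measure and random matrix approach to large dimensional robust statistics. arXiv:2006.09728.
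\bibitem{Mar} R. Maronna. Robust M-estimators of multivariate location and scatter. \emph{Ann. Statist.} 4, 1976.
\bibitem{MS} A. Montanari and B. Saeed. Universality of empirical risk minimization. arXiv:2202.08832.
\bibitem{MP} J.-C. Mourrat and D. Panchenko. Extending the Parisi formula along a Hamilton--Jacobi equation. \emph{Electron. J. Probab.} 25, 2020.
\bibitem{Pan} D. Panchenko. The Parisi formula for mixed $p$-spin models. \emph{Ann. Probab.} 42, 2014.
\bibitem{Roc} D. Rocke. Robustness properties of S-estimators of multivariate location and shape in high dimension. \emph{Ann. Statist.} 24, 1996.
\bibitem{RW} D. Rocke and D. Woodruff. Identification of outliers in multivariate data. \emph{J. Amer. Statist. Assoc.} 91, 1996.
\bibitem{RKN} E. Romanov, G. Kur and B. Nadler. Tyler's and Maronna's M-estimators: non-asymptotic concentration results. arXiv:2206.10167.
\bibitem{Rou} P. Rousseeuw. Multivariate estimation with high breakdown point. In \emph{Mathematical Statistics and Applications}, Vol.~B, Reidel, 1985.
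\bibitem{Tal} M. Talagrand. The Parisi formula. \emph{Ann. of Math.} 163, 2006.
\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{WCDS} S. Wagner, R. Couillet, M. Debbah and D. Slock. Large system analysis of linear precoding in correlated MISO broadcast channels under limited feedback. \emph{IEEE Trans. Inform. Theory} 58, 2012.
\bibitem{YLTL} C. Yaakoubi, C. Louart, M. Tiomoko and Z. Liao. Characterization of Gaussian universality breakdown in high-dimensional empirical risk minimization. arXiv:2604.03146.
\bibitem{ZCS} T. Zhang, X. Cheng and A. Singer. Marchenko--Pastur law for Tyler's M-estimator. \emph{J. Multivariate Anal.} 149, 2016.
\end{thebibliography}

\appendix
\section{Supplementary lemmas}

The first lemma is the usual net bound on the smallest singular value, taken over all subsets.

\begin{lemma}\label{lem:smin}
Under Assumptions~\ref{as:X} and~\ref{as:0}, with probability at least $1-K'e^{-n}$, every $H$ of size $h_0$ satisfies $\frac1n\sum_{i\in H}x_ix_i^T\succeq I_p/K'$.
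\end{lemma}

\begin{proof}
Let $s\in(0,1)$, and let $X_H$ be the matrix of the columns indexed by $H$. Suppose that $\|X\|\le K'\sqrt n$ and that $\|X_H^Tv\|\le s\sqrt n$ for some unit vector $v$. Then $\|X_H^Tv'\|^2\le K's^2n$ for some point $v'$ of a fixed $s$-net of the sphere, of cardinality at most $(3/s)^p$.

The small-ball bound gives $\E\exp(-(v'^Tx_i)^2/s^2)\le K's$. By independence and Markov's inequality, the event above has probability at most $K'^ns^{h_0}$ for fixed $H$ and $v'$. The union over $H$ and $v'$ has probability at most $K'^ns^{h_0-p}$. Since $h_0-p\ge n/K^2$, this is at most $e^{-n}$ for a small enough constant $s$.
\end{proof}

\begin{lemma}\label{lem:swap}
For each $n$, let $\pi$ be a probability measure on a finite set, and let $V,V'$ be real random processes on that set. Suppose that $\E e^{4|V(H)|}$ and $\E e^{4|V'(H)|}$ are at most $K'$ for all $H$. Then $\log\int e^Vd\pi$ and $\log\int e^{V'}d\pi$ have bounded second moments.

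Suppose in addition that, for every $k$ and every $\lambda\in\R^k$,
\[
\sup_{H_1,\dots,H_k}\Big|\E e^{i\sum_l\lambda_lV(H_l)}-\E e^{i\sum_l\lambda_lV'(H_l)}\Big|\longrightarrow0 .
\]
Then $\E\log\int e^Vd\pi-\E\log\int e^{V'}d\pi\to0$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $\int e^Vd\pi$ and its inverse are both at most $\int e^{|V|}d\pi$. This gives the first claim.

Let $V^B$ be $V$ clipped to $[-B,B]$. We have
\[
|\log x-\log y|\le|x-y|(1/x+1/y),\qquad \E\big(e^{V(H)}-e^{V^B(H)}\big)^2\le K'e^{-2B}.
\]
By the Cauchy--Schwarz inequality, clipping changes $\E\log\int e^Vd\pi$ by at most $K'e^{-B}$. The same holds for $V'$.

On $[e^{-B},e^B]$, the logarithm is a uniform limit of polynomials. It therefore suffices to compare the moments
\[
\E\Big(\int e^{V^B}d\pi\Big)^k=\int\E\prod_{l=1}^ke^{V^B(H_l)}\,d\pi^{\otimes k}(H_1,\dots,H_k)
\]
with the corresponding moments for $V'$. Along any sequence of $k$-tuples, the two marginal laws are tight and have the same subsequential limits. Since the product is a bounded continuous function, the two integrands differ by $o(1)$ uniformly.
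\end{proof}

\end{document}
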